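\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\def\C{{\mathbb{C}}}
\def\Q{{\mathbb{Q}}}
\def\oo{{\mathscr{O}}}
\def\Xs{{\mathscr{X}}}
\def\Kb{{\mathbf{K}}}
\def\Kt{{\widetilde{\mathbf{K}}}}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\bs{\backslash}
\def\wt{\widetilde}
\def\vol{{\mathrm{vol}}}
\def\tr{{\mathrm{tr}\,}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}

\title[Local newforms matching Arthur parameters]{LOCAL NEWFORMS FOR UNITARY AND ODD ORTHOGONAL GROUPS MATCHING ARTHUR PARAMETERS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend local newform theory from generic representations to Arthur packets.
For unramified unitary groups, an Arthur parameter determines a lattice whose discriminant is the conductor, and the packet has exactly one line fixed by the discriminant kernel of this lattice, whenever the group of the lattice is quasi-split.
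For split $SO(2n+1)$ in odd residue characteristic, we prove that every Arthur packet has newforms, and that their number, counted with signs, is one.
The newforms yield the $L$- and $\ep$-factors of the parameter.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$.
A theory of local newforms attaches to a parameter an open compact subgroup and a fixed line, from which the $L$- and $\ep$-factors can be read.
For generic representations, such a theory is due to H. Jacquet, I. I. Piatetski-Shapiro and J. A. Shalika \cite{JPSS} for $GL(N)$, to B. Roberts and R. Schmidt \cite{RS} for $PGSp(4) \simeq SO(5)$, and to T. Okazaki \cite{O} for $GSp(4)$.
B. Gross \cite{G} conjectured a theory for $SO(2n+1)$, which was studied by P.-Y. Tsai \cite{T} and Y. Cheng \cite{C1}, \cite{C2}.
H. Atobe, M. Oi and S. Yasuda \cite{AOY} treated the tempered representations of unramified $U(2n+1)$ for odd $p$ (see \cite{At} for $U(2n)$).

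However, cusp forms on classical groups are governed by Arthur parameters, and their local components are often neither generic nor tempered.
Some of these components have paramodular vectors (\cite{RS}; see also \cite{An}), but already for $PGSp(4)$ there are Arthur packets with no paramodular vector of any level.
H. Atobe, S. Kondo and S. Yasuda \cite{AKY} removed the genericity assumption for $GL(N)$, and named classical groups as the intended application.
In this paper we find the subgroups and the vectors that belong to an arbitrary Arthur parameter, in the following two cases.
\begin{itemize}
\item[(U)] $E/F$ is the unramified quadratic extension, $p$ is arbitrary, $(V,h)$ is a hermitian space of dimension $N$, and $G = U(V)$.
\item[(O)] $E = F$, $p$ is odd, $(V,h)$ is a symmetric bilinear space of dimension $N+1$ with $N = 2n \ge 2$, and $G = SO(V)$.
\end{itemize}
We regard an Arthur parameter of $G$ as an $N$-dimensional representation
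\[
\psi = \bigoplus_{b \ge 1} \phi_b \boxtimes S_b
\]
of $WD_E \times SL(2,\C)$.
Here the $\phi_b$ are tempered and $S_b$ is irreducible of dimension $b$.
It is conjugate self-dual of sign $(-1)^{N-1}$ in case (U), and symplectic in case (O).
Let $\phi_\psi(w) = \psi(w, \mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$.
Writing $a(\phi)$ for the conductor exponent of $\phi$, we set
\[
\la_i(\psi) = \sum_{b \ge i} a(\phi_b), \qquad n_\psi = \sum_i \la_i(\psi) = a(\phi_\psi).
\]
For quasi-split $G$, let $\pi_\psi$ be the direct sum, with multiplicities, of the members of the packet of $\psi$ constructed by J. Arthur \cite{A} and C. P. Mok \cite{M}.
Each member carries a character of the centralizer of $\psi$.
Its value at $s_\psi = \psi(1,-1)$ gives a decomposition $\pi_\psi = \pi_\psi^+ \oplus \pi_\psi^-$.

Let $\la = (\la_1 \ge \cdots \ge \la_N \ge 0)$ be a partition and $|\la| = \sum \la_i$.
We write $\la < \la'$ if $\la_i < \la_i'$ at the largest index $i$ where they differ.
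A lattice $L \subset V$ with dual $L^*$ is {\bf of type $\la$} if $L \subset L^*$ and $L^*/L \simeq \bigoplus_i \oo_E/\varpi^{\la_i}$.
Its discriminant kernel is
\[
\Kb(L) = \{ g \in G \mid (g-1)L^* \subset L \}.
\]
In case (O), the paramodular groups of \cite{RS} and \cite{G} are of this form, with $\la = (m,0,\ldots,0)$.
Let $\iota \in G$ be an involution that preserves $L$ and acts on $L^*/L$ by $-1$.
We take $\iota = -1$ in case (U).
In case (O) we take the negative of the reflection in a vector of $L$ of unit length, which is the Atkin--Lehner element.
For a $\Kb(L)$-fixed vector $v$ in a representation $\pi$, define
\[
Z(s)v = \frac{1}{\vol(\Kb(L))} \int_G \mathfrak{n}(g)^{-s-\frac{N}{2}} \pi(g)v \, dg,
\]
where $\mathfrak{n}(g)$ is the index in $L^*$ of $L_g = \{x \in L^* \mid gx - x \in L\}$.
This is a power series in $q_E^{-s}$ whose coefficients are Hecke operators.
Finally, set
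\[
d(s) = \begin{cases}
\prod_{j=1}^N \bigl(1-(-1)^{N-j}q^{-2s-j}\bigr)^{-1} & \mbox{in case (U),} \\
\prod_{j=1}^n \bigl(1-q^{-2s-2j}\bigr)^{-1} & \mbox{in case (O).}
\end{cases}
\]

\begin{mthm}
Assume that $G$ is quasi-split.
Let $\psi$ be an Arthur parameter of $G$, and $L \subset V$ a lattice of type $\la$.
\begin{enumerate}[i)]
\item If $|\la| < n_\psi$, then $\pi_\psi^{\Kb(L)} = \{0\}$.
\item In case (U),
\[
\dim \pi_\psi^{\Kb(L)} = \begin{cases} 1 & \mbox{if $\la = \la(\psi)$,} \\ 0 & \mbox{if $\la < \la(\psi)$.} \end{cases}
\]
\item In case (O), if $|\la| = n_\psi$, then
\[
\dim (\pi_\psi^+)^{\Kb(L)} - \dim (\pi_\psi^-)^{\Kb(L)} = \begin{cases} \pm 1 & \mbox{if $\la = \la(\psi)$,} \\ 0 & \mbox{if $\la < \la(\psi)$.} \end{cases}
\]
In particular, $\pi_\psi^{\Kb(L)} \neq \{0\}$ for every $L$ of type $\la(\psi)$.
This space is one-dimensional if the integers $b$ with $\phi_b \neq 0$ all have the same parity.
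\item If $|\la| = n_\psi$, then every $v \in \pi_\psi^{\Kb(L)}$ satisfies
\[
d(s) Z(s)v = L(s+\tfrac12,\phi_\psi)\, v, \qquad \pi_\psi(\iota)v = \ep(\tfrac12,\phi_\psi)\, v.
\]
\end{enumerate}
\end{mthm}

We call a nonzero vector of $\pi_\psi^{\Kb(L)}$, with $L$ of type $\la(\psi)$, a {\bf newform} of $\psi$.
In case (O), and in case (U) with $N$ odd, lattices of every type exist after rescaling $h$, so the theorem provides newforms for every $\psi$.
In case (U) with $N$ even, they exist in the split space when $n_\psi$ is even.
When $n_\psi$ is odd they lie in the other hermitian space, for which see Remark \ref{rem:inner}.
For tempered $\psi$, odd $N$ and odd $p$, assertion ii) is due to \cite{AOY}.

Two questions are left open.
In case (O), when both parities of $b$ occur, we prove only the signed formula and not multiplicity one.
Also, for non-tempered $\psi$ we do not determine which member of the packet contains the newform.

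The proof runs as follows.
\begin{enumerate}[i)]
\item As in \cite{AOY}, we bring newforms from $GL(N)$ by twisted endoscopy.
The input is the theorem of \cite{AKY} (sect. \ref{sec:GL}).
Both orbital integrals to be compared are counts of lattices (sect. \ref{sec:lat}).
\item The usual twisted character relation sees only the difference $\pi_\psi^+ - \pi_\psi^-$.
In case (U) we remove the signs by twisting the $\phi_b$ with even $b$ by the unramified quadratic character.
This preserves $\la(\psi)$, and the twisted trace for the new parameter computes the sum $\pi_\psi^+ + \pi_\psi^-$ (Proposition \ref{prop:U}, Theorem \ref{thm:trace}).
\item In case (O) we prove a twisted fundamental lemma for every lattice $L$.
The function that occurs on $G$ is supported on the coset $\iota\Kb(L)$ (Proposition \ref{prop:O}).
\item By the doubling method, $\iota$ and $Z(s)$ are scalars on the whole packet when $|\la| = n_\psi$ (sect. \ref{sec:zeta}).
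This turns traces of $\iota$ into dimensions.
\end{enumerate}
We take the local theorems of \cite{A} and \cite{M} as established; see \cite{AGIKMS} for the results on which they rest.

\medskip
{\bf Notation.}
Let $\oo$ and $\oo_E$ be the rings of integers of $F$ and $E$, $\varpi$ a uniformizer of $F$, and $q$, $q_E$ the orders of the residue fields.
A bar denotes the conjugation of $E/F$.
In case (O) it is trivial, and `hermitian' means symmetric.
Forms are nondegenerate and linear in the first variable.
The discriminant of a form is the class of its Gram determinant.
In case (U), $\mu$ is the unramified quadratic character of $E^\times$; its restriction $\omega$ to $F^\times$ is the character of $E/F$.
The $\ep$- and $\gamma$-factors are formed with an additive character of $F$ of conductor $\oo$, composed with the trace.
For an open compact subgroup $K$, we put $e_K = \vol(K)^{-1}\mathbf{1}_K$.

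\section{Newforms for $GL(N)$}\label{sec:GL}
For a lattice $L \subset L^*$ in a hermitian space $V$, let
\[
\Kt(L) = \{ g \in GL(V) \mid gL^* = L^*, \ (g-1)L^* \subset L \}.
\]
This group is stable under the adjoint $g \mapsto g^*$.
From now on $L$ is of type $\la$, and $D = L^*/L$ is equipped with the $E/\oo_E$-valued form induced by $h$.
In case (U), put $W = V$ and $L^\flat = L$.
In case (O), $D$ is generated by $N$ elements while $L$ has rank $N+1$.
So $L = \oo v_0 \perp L^\flat$ with $h(v_0,v_0) \in \oo^\times$, and we put $W = v_0^\perp$.
In both cases we identify $W$ with $E^N$ and set $\Kt = \Kt(L^\flat) \subset GL(N,E)$.
In a suitable basis,
\[
\Kt = \{ k \in GL(N,\oo_E) \mid k_{ij} \equiv \delta_{ij} \bmod \varpi^{\la_i} \}.
\]

The definitions of $\phi_\psi$, $\la(\psi)$ and $n_\psi$ make sense without any self-duality of $\psi$.
Let $\Pi_\psi$ be the irreducible representation of $GL(N,E)$ with parameter $\phi_\psi$.
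The following is a special case of Theorems 2.1 and 2.2 of \cite{AKY}; the partition is computed in Example 2.5 there.

\begin{thm}[\cite{AKY}]\label{thm:AKY}
The space $\Pi_\psi^{\Kt}$ is one-dimensional if $\la = \la(\psi)$.
It is zero if $\la < \la(\psi)$ or $|\la| < n_\psi$.
\end{thm}

Next we describe the twisted space $\wt{G} = GL(N,E)\theta_0$ of \cite{A} and \cite{M}.
The involution $\theta_0$ is the inverse adjoint for a form $h_0$ on $E^N$, which we may take hermitian in case (U) and alternating in case (O).
We identify $g\theta_0$ with the sesquilinear form $\beta(x,y) = h_0(g^{-1}x,y)$.
Conjugacy classes in $\wt{G}$ are then isometry classes of forms.
Define $u_\beta \in GL(N,E)$ by
\[
\overline{\beta(y,x)} = \beta(u_\beta x,y).
\]
It is an isometry of $\beta$.
The norm $(g\theta_0)^2$ equals $u_\beta$ in case (U), and $-u_\beta$ in case (O).

Let $\theta \in \wt{G}$ be the element given by $h|_W$.
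It normalizes $\Kt$, its square is $\pm 1$, and $g\theta$ is the form $h(g^{-1}x,y)$.
Put
\[
\wt{f}_L = \vol(\Kt)^{-1}\mathbf{1}_{\Kt\theta}.
\]
If $\Pi$ is irreducible, $\theta_0$-stable, and extended to $GL(N,E) \rtimes \langle \theta_0 \rangle$, then
\begin{equation}\label{eqn:twtr}
\tr \Pi(\wt{f}_L) = \tr\bigl(\theta \mid \Pi^{\Kt}\bigr).
\end{equation}
This has absolute value one when $\Pi^{\Kt}$ is a line.

\section{Lattices and orbital integrals}\label{sec:lat}
\begin{lem}\label{lem:trans}
Let $(V',h')$ be a hermitian space of the same dimension as $V$, and in case (O) of the same discriminant.
Let $\Lambda \subset \Lambda^*$ be a lattice in $V'$, and $\alpha: \Lambda^*/\Lambda \to D$ an isometry.
Then some isometry $V' \to V$ carries $(\Lambda,\alpha)$ to $(L,\mathrm{id})$.
If $V' = V$, it can be chosen in $G$.
\end{lem}
\begin{proof}
Two surjections from a free $\oo_E$-module of finite rank onto $D$ differ by an automorphism of that module.
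So we may assume that $V' = V$ as vector spaces and $(\Lambda,\Lambda^*,\alpha) = (L,L^*,\mathrm{id})$.
Then $h'(x,y) = h(kx,y)$ with $k = k^* \in \Kt(L)$.
We seek $g \in \Kt(L)$ with $k = g^*g$.

Let $\bar{L} = L/(L \cap \varpi L^*)$.
This is the reduction of a maximal self-dual summand of $L$, so $\Kt(L) \to GL(\bar{L})$ is surjective.
The group $\Kt(L)$ acts trivially on the quotient $D/\varpi D$ of $L^*/\varpi L^*$ by $\bar{L}$.
Hence $\det k$ reduces to the determinant of $k$ on $\bar{L}$.
By the classification of forms over finite fields, the reductions of $h$ and $h'$ on $\bar{L}$ are isometric.
Thus we may assume that $k$ is trivial on $\bar{L}$.
Then $k = 1+z$, where $z = z^*$ is topologically nilpotent and $zL^* \subset L$.

The map $x \mapsto x + \bar{x}$ from $\oo_E$ to $\oo$ is surjective.
Solving for one coefficient at a time, we find a power series $\varphi \in 1 + Y\oo_E[[Y]]$ with $\varphi\bar{\varphi} = 1+Y$.
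Then $g = \varphi(z)$ is as required.
For the last assertion in case (O), note that the reflection in $v_0$ fixes $(L,\mathrm{id})$.
\end{proof}

We consider triples $(\Lambda,\Lambda',\alpha)$, where $\Lambda \subset \Lambda'$ are lattices in a vector space and $\alpha: \Lambda'/\Lambda \to D$ is an isomorphism of modules.
For a sesquilinear form $\beta$ on this space, let $\Xs_D(\beta)$ be the set of triples such that $\Lambda'$ is both the left and the right dual of $\Lambda$, and
\[
\beta(x,y) \equiv h(\alpha x,\alpha y) \bmod \oo_E \qquad (x,y \in \Lambda').
\]
For a hermitian form $h'$ with an isometry $u$, let
\[
\Xs_D(h',u) = \{ (\Lambda,\Lambda',\alpha) \in \Xs_D(h') \mid (u-1)\Lambda' \subset \Lambda \}.
\]
The form on $D$ is hermitian.
So for a triple in $\Xs_D(\beta)$ and $x,y \in \Lambda'$, the element $\beta((u_\beta-1)x,y) = \overline{\beta(y,x)} - \beta(x,y)$ is integral.
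That is,
\begin{equation}\label{eqn:triv}
(u_\beta-1)\Lambda' \subset \Lambda.
\end{equation}

Let $Q \in E[t]$ be a monic separable polynomial such that $t \mapsto t^{-1}$ and the conjugation of $E$ define an involution $a \mapsto \bar{a}$ of $A = E[t]/Q$.
In case (O) we assume $Q(\pm 1) \neq 0$.
Let $T = \{a \in A \mid a\bar{a} = 1\}$, with a Haar measure.
If $T$ acts on a set $\Xs$ with open compact stabilizers $T_x$, we write
\[
|T \bs \Xs| = \sum_{x \in T \bs \Xs} \vol(T_x)^{-1}.
\]

Suppose that $u_\beta$ has characteristic polynomial $Q$.
Then the centralizer of $\beta \in \wt{G}$ is $T$.
The group $GL(N,E)$ is transitive on triples in $W$, and $\Kt$ is the stabilizer of the triple given by $L^\flat$.
This triple lies in $\Xs_D(\beta')$ exactly when $\beta' \in \Kt\theta$.
Therefore the orbital integral of $\wt{f}_L$ is
\begin{equation}\label{eqn:orb1}
O_\beta(\wt{f}_L) = |T \bs \Xs_D(\beta)|.
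\end{equation}
On $G$ we use the function
\[
f_L = \begin{cases} e_{\Kb(L)} & \mbox{in case (U),} \\ \vol(\Kb(L))^{-1}\mathbf{1}_{\iota\Kb(L)} & \mbox{in case (O).} \end{cases}
\]
Note that $\iota\Kb(L) = \{g \in G \mid (g+1)L^* \subset L\}$.
Let $\gamma \in G$.
Suppose that $u = \gamma$ has characteristic polynomial $Q$ in case (U), and that $u = -\gamma$ has characteristic polynomial $(t+1)Q$ in case (O).
Then the centralizer of $\gamma$ in $G$ is $T$, and Lemma \ref{lem:trans} gives
\begin{equation}\label{eqn:orb2}
O_\gamma(f_L) = |T \bs \Xs_D(h,u)|.
\end{equation}
All these sets are empty unless $Q \in \oo_E[t]$.

In case (U), the next lemma is a version for lattices of the argument of R. Kottwitz \cite{K} on base change of unit elements.

\begin{lem}\label{lem:bij}
Let $Q \in \oo_E[t]$ and $R = \oo_E[t]/Q$.
In case (O), assume that $Q$ is a power of $t-1$ modulo $\varpi$.
Then there is a unit $r \in 1+(t-1)R$ with $\bar{r} = tr$.
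The formula
\[
\beta(x,y) = h'(r(u)x,y)
\]
is a bijection from the pairs $(h',u)$ with characteristic polynomial $Q$ to the forms $\beta$ such that $u_\beta$ has characteristic polynomial $Q$.
It respects isomorphisms, and $\Xs_D(\beta) = \Xs_D(h',u)$.
\end{lem}
\begin{proof}
In case (O), take $r = 2(1+t)^{-1}$.
In case (U), let $R_0$ be the fixed ring of the involution.
By Galois descent for $\oo_E/\oo$, we have $R = R_0 \otimes \oo_E$, and $\{r \in R \mid \bar{r} = tr\}$ is an invertible $R_0$-module that generates $R$.
It is free because $R_0$ is semilocal, and a generator $r$ is a unit of $R$.
The image of $r$ in $R/(t-1)R$ is fixed by the involution.
It therefore lifts to a unit of $R_0$, by which we divide $r$.

We have $\overline{\beta(y,x)} = h'(\bar{r}x,y) = \beta(ux,y)$, so $u_\beta = u$.
Conversely, for a given $\beta$, the form $\beta(r(u_\beta)^{-1}x,y)$ is hermitian and has $u_\beta$ as an isometry.
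This proves the bijectivity.

Take a triple in either of the two sets.
By (\ref{eqn:triv}) or by definition, $(u-1)\Lambda' \subset \Lambda$.
Hence $\Lambda$ and $\Lambda'$ are $R$-modules, and $r$ is an automorphism of both which is trivial on $\Lambda'/\Lambda$.
It follows that the duals of $\Lambda$ for $\beta$ and for $h'$ coincide, and that $\beta \equiv h' \bmod \oo_E$ on $\Lambda'$.
So the triple lies in the other set as well.
\end{proof}

\section{Transfer of test functions}\label{sec:tr}
We first state the character relations of Theorem 2.2.1 of \cite{A} and Theorem 3.2.1 of \cite{M} in the form that we need.
The sign $\doteq$ means equality up to a constant of absolute value one, so that the normalization of transfer factors plays no role.
Write
\[
\psi = \psi_1 \oplus \psi_2, \qquad \psi_1 = \bigoplus_{b \ \mathrm{odd}} \phi_b \boxtimes S_b, \qquad \psi_2 = \bigoplus_{b \ \mathrm{even}} \phi_b \boxtimes S_b,
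\]
and $N_i = \dim \psi_i$.
The endoscopic group of $G$ attached to $s_\psi$ is the quasi-split group $H = U(N_1) \times U(N_2)$, respectively $SO(N_1+1) \times SO(N_2+1)$.
In case (U) we define the embedding of $L$-groups by the characters $(\mu^{N_2},\mu^{N_1})$.
Then $\psi$ factors through the $L$-group of $H$ and defines a stable distribution $S^H_\psi$ on $H$.
Since $s_\psi^2 = 1$, the endoscopic character relation at $s_\psi$ reads
\begin{equation}\label{eqn:ecr1}
\tr \pi_\psi(f) \doteq S^H_\psi(f^H),
\end{equation}
where $f^H$ is a transfer of $f$.

In case (U), the same group $H$ with the characters $(\mu^{N_2},\mu^{N_1+1})$ is an elliptic endoscopic datum of $\wt{G}$.
It sends our parameter of $H$ to
\[
\psi^\natural = \psi_1 \oplus (\mu \otimes \psi_2),
\]
whose two summands have opposite signs.
The twisted character relation for this datum is
\begin{equation}\label{eqn:ecr2}
\tr \Pi_{\psi^\natural}(\wt{f}) \doteq S^H_\psi(\wt{f}^H).
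\end{equation}
In case (O), the split group $G$ is itself an endoscopic group of $\wt{G}$.
If $f$ is a transfer of $\wt{f}$, then
\begin{equation}\label{eqn:ecr3}
\tr \Pi_\psi(\wt{f}) \doteq \tr \pi_\psi^+(f) - \tr \pi_\psi^-(f).
\end{equation}

All these endoscopic data are unramified.
We shall use the ordinary and the twisted fundamental lemma for unit elements.
They hold in every residue characteristic by \cite{N}, \cite{W1}, \cite{H} and \cite{LMW}.

\begin{prop}\label{prop:U}
In case (U), let $V$ be any hermitian space of dimension $N$.
For every $L$, the functions $f_L$ on $G$ and $\wt{f}_L$ on $\wt{G}$ have the same transfer to $H$, up to a constant of absolute value one.
\end{prop}
\begin{proof}
Let $y = (y_1,y_2) \in H$ have characteristic polynomials $Q_1, Q_2$, with $Q = Q_1Q_2$ separable.
We must compare
\[
J_L(y) = \sum_\gamma \Delta(y,\gamma) O_\gamma(f_L), \qquad \wt{J}_L(y) = \sum_\beta \wt{\Delta}(y,\beta) O_\beta(\wt{f}_L).
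\]
Here the sums are over the classes with polynomial $Q$.
The Weyl discriminants and the constants relating the measures are included in the transfer factors $\Delta$, $\wt{\Delta}$.
Both sums vanish unless $Q$ is integral, which we now assume.
By Lemma \ref{lem:trans}, $\Xs_D(h',u)$ is empty unless $h'$ is isometric to $h$.
So by (\ref{eqn:orb2}) we may let the first sum run over all classes of pairs $(h',u)$ with polynomial $Q$.

Let $A_0 = A_{1,0} \times A_{2,0}$ be the fixed algebra of the involution of $A$, decomposed according to $Q = Q_1Q_2$.
The group $C = A_0^\times/\{a\bar{a} \mid a \in A^\times\}$ acts simply transitively on the classes of pairs $(h',u)$, and on the classes of forms $\beta$, by composing the first variable with $a \in A_0^\times$.
The bijection of Lemma \ref{lem:bij} is $C$-equivariant.
Define characters of $C$ by $\kappa_i(a) = \omega(N_{A_{i,0}/F}(a_i))$ for $i = 1,2$.
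Each of $\Delta$ and $\wt{\Delta}$ transforms under $C$ by $\kappa_1$ or by $\kappa_2$, the index depending only on the endoscopic datum (\cite{W2}, Proposition 1.10).
The character $\kappa_1\kappa_2$ measures the change of the discriminant of $h'$.
Hence, for corresponding classes,
\[
\wt{\Delta}(y,\beta) = c(y)\, \sigma^{\mathrm{ord}(\det h')} \Delta(y,(h',u)),
\]
where $\sigma = \pm 1$ is fixed and $c(y)$ depends only on $y$.
By (\ref{eqn:orb1}), (\ref{eqn:orb2}) and Lemma \ref{lem:bij},
\begin{equation}\label{eqn:cy}
\wt{J}_L(y) = \sigma^{|\la|} c(y) J_L(y)
\end{equation}
for every $L$ in either hermitian space.

It remains to determine $c(y)$, and for this we take $L$ self-dual.
By the two fundamental lemmas, both $J_L(y)$ and $\wt{J}_L(y)$ are the stable orbital integral at $y$ of the unit element of $H$, up to constants of absolute value one independent of $y$.
This integral is not zero.
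Indeed, $R_i = \oo_E[t]/Q_i$ is Gorenstein, hence so is its fixed ring $R_{i,0}$.
If $\ell$ generates the $R_{i,0}$-module $\mathrm{Hom}_{\oo}(R_{i,0},\oo)$, then $(\ell \otimes 1)(x\bar{x}')$ is a hermitian form for which $R_i$ is self-dual and $t$ is an isometry.
Thus the stable class of $y$ meets a hyperspecial subgroup of $H$.
It follows that $c(y)$ is a constant of absolute value one, and (\ref{eqn:cy}) gives the assertion.
\end{proof}

\begin{prop}\label{prop:O}
In case (O), let $G$ be split.
For every $L$, the function $f_L$ is a transfer of $\wt{f}_L$.
\end{prop}
\begin{proof}
Put
\[
J_D(Q) = \sum_{(h',u)} |T \bs \Xs_D(h',u)|, \qquad \wt{J}_D(Q) = \sum_\beta |T \bs \Xs_D(\beta)|.
\]
The first sum is over the classes of pairs such that $u$ has characteristic polynomial $(t+1)Q$ and $h'$ has the discriminant of $h$.
The second is over the classes of forms such that $u_\beta$ has characteristic polynomial $Q$.
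Since $O(V) = G \times \{\pm 1\}$, Lemma \ref{lem:trans} and (\ref{eqn:orb2}) show that $J_D(Q)$ is a stable orbital integral of $f_L$.

The transfer factor of this datum is $1$ (\cite{W2}).
As $p$ is odd, the two Weyl discriminants agree, and the measures on the two centralizers correspond through their identifications with $T$ (see \cite{MW}, I.2.4).
So the assertion is that $J_D(Q) = \wt{J}_D(Q)$.
For $D = 0$ this is the twisted fundamental lemma:
\begin{equation}\label{eqn:FL}
J_0(Q) = \wt{J}_0(Q) \qquad \mbox{for $Q$ of any even degree.}
\end{equation}
In $J_0(Q)$ the prescribed discriminant may be the class of any unit, since the dimension is odd and $h'$ can be multiplied by a unit.

We may assume that $Q$ is integral.
We separate its roots modulo $\varpi$, as in the descent arguments of \cite{BWW} and \cite{W1}.
Write $Q = Q_1Q_2$, where $Q_1$ is a power of $t-1$ modulo $\varpi$ and $Q_2(1) \in \oo^\times$.
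Both factors are reciprocal of even degree, and $T = T_1 \times T_2$.
The space of $\beta$ is the sum of the kernels of $Q_1(u_\beta)$ and $Q_2(u_\beta)$.
These are orthogonal on both sides, so $\beta = \beta_1 \perp \beta_2$.

For a triple in $\Xs_D(\beta)$, the lattices are $\oo[u_\beta]$-modules by (\ref{eqn:triv}), and so they decompose accordingly.
On the second component $u_\beta - 1$ is invertible over $\oo$, so (\ref{eqn:triv}) forces $\Lambda_2' = \Lambda_2$.
Hence $\Xs_D(\beta) = \Xs_D(\beta_1) \times \Xs_0(\beta_2)$, and
\begin{equation}\label{eqn:prod1}
\wt{J}_D(Q) = \wt{J}_0(Q_2) \sum_{\beta_1} |T_1 \bs \Xs_D(\beta_1)|.
\end{equation}

In the same way $(h',u) = (h_1,u_1) \perp (h_2,u_2)$, with characteristic polynomials $Q_1$ and $(t+1)Q_2$.
Since $2$ is a unit, $u_2 - 1$ is invertible over $\oo$.
So $\Xs_D(h',u) = \Xs_D(h_1,u_1) \times \Xs_0(h_2,u_2)$.
If the first factor is not empty, then the discriminants of $h_1$ and $h$ both have order $|\la|$ modulo $2$.
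The discriminant prescribed for $h_2$ is then the class of a unit, and the sum over $(h_2,u_2)$ is $J_0(Q_2)$.
Therefore
\begin{equation}\label{eqn:prod2}
J_D(Q) = J_0(Q_2) \sum_{(h_1,u_1)} |T_1 \bs \Xs_D(h_1,u_1)|,
\end{equation}
with no condition on the discriminant of $h_1$.
The sums in (\ref{eqn:prod1}) and (\ref{eqn:prod2}) agree term by term, by Lemma \ref{lem:bij}.
The remaining factors agree by (\ref{eqn:FL}).
\end{proof}

Combining these two propositions with (\ref{eqn:twtr}) and (\ref{eqn:ecr1})--(\ref{eqn:ecr3}), we obtain identities valid at every level.

\begin{thm}\label{thm:trace}
Let $G$ be quasi-split.
For every Arthur parameter $\psi$ and every lattice $L$ of any type $\la$, we have in case (U)
\[
\dim \pi_\psi^{\Kb(L)} = \bigl| \tr\bigl(\theta \mid \Pi_{\psi^\natural}^{\Kt}\bigr) \bigr|,
\]
and in case (O)
\[
\tr\bigl(\iota \mid (\pi_\psi^+)^{\Kb(L)}\bigr) - \tr\bigl(\iota \mid (\pi_\psi^-)^{\Kb(L)}\bigr) \doteq \tr\bigl(\theta \mid \Pi_\psi^{\Kt}\bigr).
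\]
\end{thm}

\section{Zeta integrals}\label{sec:zeta}
In this section $G$ is quasi-split.
Let $G'$ be the full isometry group of $V$, and define $\Kb'(L) \subset G'$ and $\mathfrak{n}$ on $G'$ by the same formulas as for $G$.
Since $L_{g^{-1}} = gL_g$, we have $\mathfrak{n}(g^{-1}) = \mathfrak{n}(g)$.
The function $\mathfrak{n}$ is bi-invariant under $\Kb'(L)$ and invariant under conjugation by $\iota$.
Its level sets are compact, and it equals $1$ exactly on $\Kb'(L)$.
So $Z(s)$ is a power series in $X = q_E^{-s}$ with coefficients in $\mathrm{End}(\pi^{\Kb(L)})$.
It commutes with $\iota$, and its constant term is $1$.

We recall what we need of the doubling method.
Let $V^\square = V \oplus V$ with the form $h^\square = h \oplus (-h)$.
Let $P$ be the stabilizer of the diagonal $V^\triangle$ in the similitude group of $V^\square$.
Let $I(s)$ be the representation obtained by normalized induction from the character $\delta_P^{s/N}$, which on isometries is $|\det|_E^s$ on $V^\triangle$.
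Let $M(s): I(s) \to I(-s)$ be the standard intertwining operator for the element $(1,-1)$.
For an irreducible representation $\pi$ of $G'$ and $\Phi \in I(s)$, put $\mathcal{Z}(\Phi) = \int_{G'} \Phi((g,1))\pi(g)\,dg$.
\begin{enumerate}[(a)]
\item The integral converges for $\Re s \gg 0$ and continues to a rational function of $X$ on standard sections.
There is a nonzero function $m(s)$, independent of $\pi$, such that
\[
\mathcal{Z}(M(s)\Phi) = m(s)\pi(-1)\gamma(s+\tfrac12,\pi)\mathcal{Z}(\Phi).
\]
In case (O), $\gamma(s,\pi)$ depends only on $\pi|_G$ (\cite{LR}).
\item If $L$ is self-dual and $\pi$ has a $\Kb(L)$-fixed vector, then $d(s)Z(s) = L(s+\frac12,\pi)$ and $\gamma(s,\pi) = L(1-s,\pi)/L(s,\pi)$ (\cite{PSR}, \cite{LR}).
\item If $\pi$ is tempered with parameter $\phi$, the integral converges absolutely for $\Re s \ge 0$ (\cite{Y}, sect. 7).
Moreover $\gamma(s,\pi) = \gamma(s,\phi)$.
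This follows from \cite{LR}, \cite{A}, \cite{M} by comparing global functional equations; see \cite{AG}, Appendix B.
\end{enumerate}
The identification of $Z(s)$ with a doubling integral, implicit in (b), is given in the next proof.
For self-dual $L$ the section used there is the usual spherical one.
A section of the same kind was used by Y. Liu \cite{L} for almost self-dual hermitian lattices.

\begin{prop}\label{prop:FE}
Let $\pi$ be an irreducible representation of $G$.
On $\pi^{\Kb(L)}$ we have
\[
d(-s)Z(-s) = \pi(\iota)\, q_E^{|\la|s}\, \gamma(s+\tfrac12,\pi)\, d(s)Z(s).
\]
\end{prop}
\begin{proof}
Let $\Lambda \subset V^\square$ be a lattice which is self-dual for $ch^\square$, for some $c \in F^\times$.
Let $\|\Lambda\|$ be the volume of $\Lambda \cap V^\triangle$, for the Haar measure on $V^\triangle \simeq V$ in which a lattice and its dual for $ch$ have reciprocal volumes.
Then
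\[
\Phi_s^\Lambda(g) = \|g\Lambda\|^{s+\frac{N}{2}}
\]
belongs to $I(s)$.
By the Iwasawa decomposition, it spans the vectors fixed by the stabilizer of $\Lambda$.
The similitude group permutes these lattices transitively, so all $\Phi_s^\Lambda$ are right translates of one another.
Hence
\[
M(s)\Phi_s^\Lambda = m_0(s)\Phi_{-s}^\Lambda
\]
with $m_0(s) \neq 0$ independent of $\Lambda$ and of $c$.

Take the self-dual lattice $\Lambda = \{(x,y) \in L^* \oplus L^* \mid x-y \in L\}$.
Then $(g,1)\Lambda \cap V^\triangle \simeq L_{g^{-1}}$, and $L^*$ has volume $q_E^{|\la|/2}$.
Thus
\[
\Phi_s^\Lambda((g,1)) = q_E^{\frac{|\la|}{2}(s+\frac{N}{2})}\, \mathfrak{n}(g)^{-s-\frac{N}{2}}.
\]
Let $v \in \pi^{\Kb(L)}$ satisfy $\pi(\iota)v = \eta v$.
In case (U), $\pi(-1) = \eta$.
In case (O), we extend $\pi$ to $G'$ by $\pi(-1) = \eta$.
Then $v$ is fixed by the reflection $-\iota$, hence by $\Kb'(L)$, and $G'/\Kb'(L) = G/\Kb(L)$.
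In both cases, (a) gives
\begin{equation}\label{eqn:m1}
Z(-s)v = m_1(s)\, \eta\, q_E^{|\la|s}\, \gamma(s+\tfrac12,\pi)\, Z(s)v, \qquad m_1 = m/m_0.
\end{equation}
The function $m_1$ is independent of $\pi$ and $L$.
The same computation, with the same $m_1$, applies to lattices in $(V,ch)$.
Since $G$ is quasi-split, $(V,ch)$ has a self-dual lattice for some $c$.
Applying (\ref{eqn:m1}) to this lattice and an unramified $\pi$, we obtain $m_1(s) = d(s)/d(-s)$ from (b).
\end{proof}

The next proof compares degrees in a functional equation, as in \cite{JPSS} and \cite{O}.

\begin{lem}\label{lem:std}
Let $I$ be a standard module of $G$ with Langlands parameter $\phi$.
If $|\la| < a(\phi)$, then $I^{\Kb(L)} = \{0\}$.
If $|\la| = a(\phi)$, then $d(s)Z(s)$ and $\iota$ act on $I^{\Kb(L)}$ by the scalars $L(s+\frac12,\phi)$ and $\ep(\frac12,\phi)$.
\end{lem}
\begin{proof}
Suppose first that $I$ is tempered and $I^{\Kb(L)} \neq \{0\}$.
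Put
\[
B(X) = d(s)Z(s)/L(s+\tfrac12,\phi).
\]
We have $L(s,\phi^\vee) = L(s,\phi)$.
So Proposition \ref{prop:FE} and (c) give
\[
B(X^{-1}) = \ep(\tfrac12,\phi)\, X^{a(\phi)-|\la|}\, I(\iota) B(X).
\]
The rational function $B$ has no pole for $|X| \le 1$, by (c) and the form of $d(s)$.
By the functional equation it has no finite pole at all, so it is a polynomial with $B(0) = 1$.
Its degree is then $|\la| - a(\phi)$, and therefore $|\la| \ge a(\phi)$.
In case of equality, $B = 1$ and $I(\iota) = \ep(\frac12,\phi)$.

In general, $I$ is a member of a family
\[
I_z = \tau_1|\det|^{z_1} \times \cdots \times \tau_k|\det|^{z_k} \rtimes \pi_0, \qquad z \in \C^k,
\]
with tempered $\tau_i$ and $\pi_0$.
Let $\phi_z$ be the corresponding parameter.
The numbers $a(\phi_z)$ and $\ep(\frac12,\phi_z)$ do not depend on $z$.
Evaluation at representatives of the double cosets identifies all the spaces $I_z^{\Kb(L)}$.
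The operator $\iota$ and the coefficients of the power series $d(s)Z(s)/L(s+\frac12,\phi_z)$ are then polynomials in the $q_E^{\pm z_i}$.
For imaginary $z$, $I_z$ is a direct sum of tempered representations with parameter $\phi_z$, and the assertions hold.
Hence they hold for all $z$.
\end{proof}

For Langlands parameters of a general linear group, write $\phi' \succeq \phi$ if $\gamma(s,\phi') = \gamma(s,\phi)$ and $L(s,\phi')/L(s,\phi)$ is a polynomial in $X$.
This relation is transitive and compatible with direct sums.
The order of growth of $\gamma(s,\phi)$ as $X \to \infty$ is $a(\phi) + \deg L(s,\phi)^{-1}$.
Hence $\phi' \succeq \phi$ implies $a(\phi') \ge a(\phi)$, and in case of equality the $L$- and $\ep$-factors agree.

\begin{lem}\label{lem:order}
Each member of the packet of $\psi$ is a constituent of a standard module whose parameter $\phi$ satisfies $\phi \succeq \phi_\psi$.
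\end{lem}
\begin{proof}
By the theory of Godement and Jacquet (\cite{J}), every constituent of the standard module of a general linear group with parameter $\phi$ has parameter $\succeq \phi$.
Inverting a triangular matrix, we see that the twisted character of $\Pi_{\psi_i}$ is a combination of twisted characters of standard modules with parameters $\varphi_i \succeq \phi_{\psi_i}$.
Consequently $S^H_\psi$ is a combination of the stable standard characters of $H$ attached to such pairs $(\varphi_1,\varphi_2)$; see sect. 2.2 of \cite{A} and sect. 3.2 of \cite{M}.
Transfer commutes with parabolic induction.
So, by the tempered character relations, each of these transfers to a combination of standard characters of $G$ with parameter $\varphi_1 \oplus \varphi_2 \succeq \phi_\psi$.
By (\ref{eqn:ecr1}), the character of $\pi_\psi$ is a combination of such standard characters.
Every member of the packet occurs in $\pi_\psi$ with positive multiplicity, and hence in one of these standard modules.
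\end{proof}

\section{Construction of newforms}\label{sec:proof}
We can now prove the Main Theorem.
Let $\pi$ be a member of the packet with $\pi^{\Kb(L)} \neq \{0\}$.
Take a standard module $I$ with parameter $\phi \succeq \phi_\psi$ as in Lemma \ref{lem:order}.
Then $\pi^{\Kb(L)}$ is a subquotient of $I^{\Kb(L)}$, and Lemma \ref{lem:std} gives
\[
|\la| \ge a(\phi) \ge n_\psi.
\]
This proves i).
If $|\la| = n_\psi$, then $\phi$ and $\phi_\psi$ have the same $L$- and $\ep$-factors, and iv) follows from Lemma \ref{lem:std}.

In case (U), $\la(\psi^\natural) = \la(\psi)$ because $\mu$ is unramified.
By Theorem \ref{thm:AKY}, the space $\Pi_{\psi^\natural}^{\Kt}$ is a line for $\la = \la(\psi)$, and zero for $\la < \la(\psi)$.
Now ii) follows from Theorem \ref{thm:trace}.

In case (O), let $|\la| = n_\psi$.
By iv), $\iota$ acts by one and the same sign on $(\pi_\psi^+)^{\Kb(L)}$ and on $(\pi_\psi^-)^{\Kb(L)}$.
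So Theorem \ref{thm:trace} becomes
\[
\bigl| \dim (\pi_\psi^+)^{\Kb(L)} - \dim (\pi_\psi^-)^{\Kb(L)} \bigr| = \bigl| \tr\bigl(\theta \mid \Pi_\psi^{\Kt}\bigr) \bigr|,
\]
and the formula in iii) follows from Theorem \ref{thm:AKY}.
If all $b$ have the same parity, then $s_\psi$ is central in the dual group.
As $G$ is split, the characters of the members are trivial on the center, so $\pi_\psi^- = 0$.
This finishes the proof.

\begin{Rem}
For $PGSp(4) \simeq SO(5)$ the types are as follows, where $\chi$ is a character with $\chi^2 = 1$.
\[
\begin{array}{c|c}
\psi & \la(\psi) \\ \hline
\phi \boxtimes S_1 & (a(\phi),0,0,0) \\
\phi \boxtimes S_1 \oplus \chi \boxtimes S_2 & (a(\phi)+a(\chi),a(\chi),0,0) \\
\phi \boxtimes S_2 & (a(\phi),a(\phi),0,0) \\
\chi \boxtimes S_4 & (a(\chi),a(\chi),a(\chi),a(\chi))
\end{array}
\]
The third line consists of the packets of Soudry and of Howe--Piatetski-Shapiro type.
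Each of them has a unique newform, up to scalars, for every lattice of the stated type.
Only on the second line, of Saito--Kurokawa type, do both parities occur.
\end{Rem}

\begin{Rem}
In case (O), let $\psi$ be tempered, and let $L$ be the sum of a line and a split self-dual lattice of rank $2n$.
Then the member $\pi$ containing the newform is the generic one, by the argument used for unitary groups in \cite{AOY}.
Indeed, $\pi$ has a vector fixed by $SO(2n,\oo)$.
By the proof of Lemma 12.5 of \cite{GS}, it maps nontrivially to an unramified tempered representation of the split $SO(2n)$.
The parameter of the latter has the form $\tau \oplus \tau^\vee$, so the character attached to $\pi$ is trivial by \cite{W3}.
For odd $p$, this supplies the existence statement to which \cite{C1} and \cite{C2} reduce the conjecture of Gross.
\end{Rem}

\begin{Rem}\label{rem:inner}
In case (U), let $G$ be not quasi-split.
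Then (\ref{eqn:ecr1}), suitably normalized, defines $\pi_\psi$ as a virtual representation (\cite{MR}).
Since Proposition \ref{prop:U} holds for every $V$, the virtual dimension of $\pi_\psi^{\Kb(L)}$ has absolute value $1$ for $\la = \la(\psi)$.
It is $0$ if $\la < \la(\psi)$ or $|\la| < n_\psi$.
So i) and ii) hold for $G$ whenever $\pi_\psi$ is a true representation, as it is for tempered $\psi$.
This positivity is announced for all $\psi$ in \cite{MR}; we have not used it.
\end{Rem}

\end{document}
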